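\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sumthm}[thm]{Summary Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\lmut}{\mathbb{L}}
\newcommand{\D}{\mathrm{D}^b}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sod}[1]{\langle #1\rangle}
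\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Spherical twists as monodromy of the quantum connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective Calabi-Yau manifold. Let $Z$ be a smooth divisor in $X$, the critical locus of an ordinary flop of $X$ arising from variation of GIT, or a manifold containing $X$ as an anticanonical divisor. Assuming that the quantum products of $X$ and $Z$ converge, we continue the quantum connection of $X$ to a punctured disc, and we show that its monodromy consists of twists along the Stokes decomposition of the quantum connection of $Z$. Neither a mirror nor a toric structure is used.

When the Stokes decomposition comes from a semiorthogonal decomposition, as it always does for $\dim Z\le 2$, the monodromy lifts to an action on $\D(X)$ by spherical twists. For such flops over a projective space, this proves the interpretation of fractional window shifts proposed by Halpern-Leistner and Shipman.
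\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry suggests that the derived category of a Calabi-Yau manifold $X$ is one fiber of a local system of categories over a K\"ahler moduli space. One consequence, which goes back to Kontsevich, can be stated without a mirror. Identify flat sections of the quantum connection with $K$-theory classes using the Gamma class \cite{I1}, and continue the connection away from the large volume limit. Its monodromy should then be induced by autoequivalences of $\D(X)$. The known results of this kind mostly concern toric varieties and related linear quotients, where the flat sections are hypergeometric functions \cite{Ho,BH,CIJ,SV}.

Halpern-Leistner and Shipman \cite{HS} sharpened the prediction near a wall. A crepant GIT wall crossing with critical locus $Z$ gives a spherical functor $f:\D(Z)\to \D(X)$, whose twist $T_f$ is the window shift. They showed that every semiorthogonal decomposition of $\D(Z)$ factors $T_f$ into smaller twists. They then conjectured that if $Z$ has a full exceptional collection $E_1,\dots,E_N$, the singular point of the quantum connection on the wall breaks into $N$ points, with monodromies $T_{f(E_i)}$. Their evidence was a count of points on toric discriminants, later extended in \cite{KS}. For a general compact $X$ there is no formula for the discriminant or for the flat sections.

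In this paper we determine the monodromy without such formulas. Let $X$ be a smooth projective variety of dimension $n$ with trivial canonical bundle. We treat three kinds of spherical functor $f:\D(Z)\to\D(X)$, with $Z$ smooth, projective and connected:
\begin{enumerate}
\item[(a)] $Z\subset X$ is a divisor, and $f$ is the pushforward;
\item[(b)] $Z$ is the critical locus of a free crepant wall crossing $X\dashrightarrow X'$ (Section \ref{sect:master}), with exceptional locus $Z\xleftarrow{\pi}E\xrightarrow{j}X$, and $f=j_*\pi^*$;
\item[(c)] $X\subset Z$ is an anticanonical divisor, and $f$ is the restriction.
\end{enumerate}
We do not require $Z$ to be contractible in (a), or Fano in (c).

The quantum connection of $Z$ has an irregular singularity. Sorting its solutions by their exponential behavior gives the \emph{Stokes decomposition} of $K(Z)$, which is semiorthogonal for the Euler form. A summand $B$ of a semiorthogonal decomposition of $K(Z)$ determines an automorphism $T_B=1-f|_B\circ (f|_B)^R$ of $K(X)$, where $R$ denotes the right adjoint.

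\begin{sumthm}[K\"ahler monodromy $=$ Stokes data]
Suppose that the quantum products of $X$ and $Z$ converge. Then the quantum connection of $X$ continues analytically to a disc with finitely many punctures $p_1,\dots,p_k$. The monodromy around $p_j$ is $T_{B_j}$, where $K(Z)=\sod{B_1,\dots,B_k}$ is obtained from the Stokes decomposition by mutating and then grouping consecutive summands (Theorem \ref{thm:main}).
\end{sumthm}

The Stokes decomposition is expected to come from $\D(Z)$. In the semisimple case this is Gamma conjecture II \cite{GGI}; see \cite{SS} for the general case. Thus a question about the Gromov-Witten theory of $X$ becomes a question about $Z$ alone.

\begin{sumthm}[Monodromies are autoequivalences]
Keep the convergence hypothesis. If the Stokes decomposition comes from a semiorthogonal decomposition of $\D(Z)$, then the monodromy on the punctured disc lifts to an action on $\D(X)$ by spherical twists whose product is $T_f$ (Corollary \ref{cor:lift}). This applies to every smooth surface in a Calabi-Yau threefold, and to every flop of type \textup{(b)} in dimension at most five.

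If $Z$ is a projective space, or more generally satisfies the hypotheses of Corollary \ref{cor:FEC}, then exactly $\dim K(Z)$ punctures have nontrivial monodromy. Their monodromies are the twists $T_{f(E_i)}$ for a full exceptional collection on $Z$.
\end{sumthm}

The proof is a quantum version of the principle in \cite{HS} that a spherical twist is a mutation inside a larger category. We find the quantum connections of $X$ and $Z$ inside that of the master space $M$ of the wall crossing. The discriminant of $X$ is far from the large volume limit of $X$, but it appears inside the large volume region of $M$, as the place where an eigenvalue belonging to $Z$ meets the eigenvalue belonging to $X$. The connection of $M$ is holomorphic there, so the monodromy is computed by mutations. A topological argument identifies these mutations without locating the collisions.

\begin{rem}
Convergence of quantum cohomology is presupposed by the prediction and is conjectured for all projective manifolds. We assume it and do not prove it. We also do not treat walls with singular exceptional loci, or flops whose other side is an orbifold.
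\end{rem}

\begin{rem}
For Fano $Z$, the local Calabi-Yau $K_Z$ and the ambient part of an anticanonical section are related to $Z$ by a Laplace transform \cite{IMM}, and it is classical that Laplace transforms turn Stokes data into monodromy \cite{BJL,Du}. This is the closest precedent for (a) and (c). Continuation of quantum cohomology across ordinary flops is due to Lee, Lin, Qu and Wang \cite{LLQW}. They work formally in the other K\"ahler parameters, where the punctures above have not yet separated. Related predictions and examples in physics appear in \cite{AHK,LR}. Our main input is the decomposition theorem of Iritani, Iritani--Koto and Gu--Yu--Yu \cite{I2,IK,GYY}.
\end{rem}

\section{Quantum connections and Stokes decompositions}\label{sect:background}

We begin with notation and standard facts, following \cite{I1,GGI}. For a smooth projective variety $V$, let $H_V=H^{\mathrm{even}}(V;\bC)$, and let $K(V)$ be the complexified topological $K^0$ with its Euler form $\chi$. Write $\tau=\sum\tau_k\in H_V$ with $\tau_k\in H^{2k}$. In the big quantum product $\star_\tau$ a curve class $d$ is weighted by $e^{\tau_1\cdot d}$.

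Let $U_V\subset H_V$ be the open domain of absolute convergence, and call $V$ \emph{convergent} if $U_V\ne\emptyset$. Then $U_V$ is connected, and it contains all $\tau$ with $-\re\tau_1$ sufficiently ample and $\tau_2,\tau_3,\dots$ small. It is invariant under translation by $H^0$ and $2\pi iH^2(V;\bZ)$, and under the flow of the Euler field $\Eu=c_1+\sum(1-k)\tau_k$.

The quantum connection is
\[
\nabla_\phi=\partial_\phi+z^{-1}\phi\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star_\tau+\mu,
\]
where $\mu=k-\frac12\dim V$ on $H^{2k}$. Its flat sections are
\[
s_V(\alpha)=(2\pi)^{-\dim V/2}L_V(\tau,z)z^{-\mu}z^{c_1}\hG_V\Ch(\alpha),\qquad\alpha\in K(V).
\]
Here $L_V=e^{-\tau/z}+\cdots$ is the usual fundamental solution and $\Ch=\sum(2\pi i)^k\mathrm{ch}_k$. One has $(s_V(\alpha)(e^{-\pi i}z),s_V(\beta)(z))=\chi(\alpha,\beta)$. Tensoring $\alpha$ by a line bundle of class $h$ is the same as translating $\tau$ by $-2\pi ih$. Finally
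\begin{equation}\label{eq:homog}
z^\mu s_V(\alpha)(\tau,z)=s_V(\alpha)\Big(\sum z^{k-1}\tau_k-c_1\log z,\ 1\Big),
\end{equation}
so the Euler flow only rescales $z$.

By \emph{eigenvalues} we always mean those of $\Eu\star_\tau$. If all contributing curves have $c_1\cdot d\le0$, then $\Eu\star_\tau-\tau_0$ raises degree. In that case $\tau_0$ is the only eigenvalue, and the equation in $z$ is regular singular after removing the factor $e^{-\tau_0/z}$.

We write $\sod{A_1,\dots,A_m}$ for a direct sum of nondegenerate subspaces with $\chi(A_j,A_i)=0$ for $j>i$. The mutation $\lmut_A\beta$ is $\beta-\alpha$, where $\alpha\in A$ is determined by $\chi(A,\beta-\alpha)=0$.

\begin{lem}\label{lem:stokes}
\begin{enumerate}
\item Suppose horizontal lines divide the eigenvalues into groups, numbered from the top. The corresponding formal decomposition of $\nabla$ at $z=0$ lifts uniquely to a sector containing $\re z\ge0$. This gives a decomposition $K(V)=\sod{A_1,\dots,A_m}$ which is locally constant in $\tau$.
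\item Along a path on which distinct eigenvalues remain distinct, the decomposition by single eigenvalues changes by mutations. When $w'$ rises past $w$ on its left, $\sod{A,A'}$ becomes $\sod{\lmut_AA',A}$. For $\beta\in A'$, the section $s_V(\beta-\lmut_A\beta)$ is exponentially smaller than $e^{-w'/z}$ as $z\to0^+$.
\end{enumerate}
\end{lem}
\begin{proof}
The lift is Sibuya's block diagonalization with parameters; see \cite{Si}, \cite[Ch.~II]{Sa} and \cite[\S2]{GGI}. Semiorthogonality follows by evaluating the pairing as $z\to0$ along the imaginary axis. For (2), treat the eigenvalues on one horizontal line as a single group. Their total subspace does not change as they cross, and neither does its filtration by growth along $z>0$. On each side of the crossing, semiorthogonality recovers the summands from this filtration.
\end{proof}

The \emph{Stokes decomposition} of $K(V)$ is the decomposition by single eigenvalues at a general point of $U_V$. It is well defined up to mutation.

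\subsection{Continuation and twists}

For the Calabi-Yau manifold $X$, the $A$-model variation of Hodge structure lives over $U_X\cap H^2(X)$. It is the constant local system $K(X)$, together with the filtration of its dual by
\[
G^k(\tau)=\{\alpha\mapsto(\phi,s_X(\alpha)(\tau,1))\ :\ \phi\in H^{\le 2k}(X)\}.
\]
The flat coordinate $\tau$ becomes multivalued away from large volume, so one must continue along an auxiliary space.

\begin{defn}\label{def:cont}
A \emph{continuation} of the quantum connection of $X$ is a meromorphic flat bundle on a connected complex manifold $\cU$, with a meromorphic filtration of its dual. Over a nonempty open set $\cU_0$ it is equipped with an isomorphism to the pullback of $(K(X),G^\bullet)$ along a submersion $\cU_0\to U_X\cap H^2(X)$.
\end{defn}

Loops based in $\cU_0$ which avoid the poles act on $K(X)$. Along such a loop the period map of $X$ continues analytically in all of its variables, and it returns transformed by the monodromy.

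We also need some linear algebra. Let $(\cK,\chi)$ be a space with a nondegenerate bilinear form, let $\Lambda$ carry a nondegenerate $(-1)^n$-symmetric form, and let $\rho:\cK\to\Lambda$ satisfy
\begin{equation}\label{eq:sym}
\langle\rho\alpha,\rho\beta\rangle=\chi(\alpha,\beta)+(-1)^n\chi(\beta,\alpha).
\end{equation}
For a nondegenerate subspace $A\subset\cK$ put $T_A(u)=u-\rho\alpha$, where $\alpha\in A$ is determined by $\chi(\alpha',\alpha)=\langle\rho\alpha',u\rangle$ for all $\alpha'\in A$.

\begin{lem}\label{lem:twist}
$T_A$ is an isometry. If $\chi(B,A)=0$, then
\[
T_AT_B=T_{A\oplus B}=T_{\lmut_AB}T_A,\qquad \rho(\lmut_A\beta)=T_A(\rho\beta)\quad\text{for }\beta\in B.
\]
Thus mutations act on tuples of twists by Hurwitz moves.
\end{lem}
\begin{proof}
The first claim follows by expanding $\langle u-\rho\alpha,u'-\rho\alpha'\rangle$ using \eqref{eq:sym}. For $\alpha'\in A$ and $\beta\in B$ we have $\langle\rho\alpha',\rho\beta\rangle=\chi(\alpha',\beta)$, which gives the last formula. It also shows that if $T_Bu=u-\rho\beta$ and $T_AT_Bu=u-\rho\beta-\rho\alpha$, then $\alpha+\beta$ solves the equation defining $T_{A\oplus B}u$. The same argument applies to $A\oplus B=\sod{\lmut_AB,A}$.
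\end{proof}

In each of the cases (a), (b), (c), the map $f:K(Z)\to K(X)$ satisfies \eqref{eq:sym}, by the Koszul formula and Serre duality. This defines the operators $T_B$ of the introduction.

\section{Grade restriction windows are Stokes summands}\label{sect:walls}

In this section we recall the formal decomposition theorem for two kinds of discrepant wall, and deduce the analytic form that we need.

Let $\fB$ be the stack of semistable points at a wall for a $\bC^*$-action on a smooth projective variety. Assume that the action on this locus is free except along one fixed component $F$, whose normal bundle $N_+\oplus N_-$ has weights $\pm1$ and ranks $(a,b)$. Let $W\subset\fB$ be the quotient containing $\bP(N_+)$, let $W\to\overline W$ be its contraction, and write $F\xleftarrow{\pi}\bP(N_+)\xrightarrow{j}W$. Put $c=a-b$ and $\iota=j_*\pi^*:K(F)\to K(W)$. We consider two cases.
\begin{itemize}
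\item $(a,b)=(r+1,r)$ with $r\ge1$. Let $W_1$ be the other quotient. Every $\alpha\in K(W_1)$ extends uniquely to a class on $\fB$ with weights in the window $[0,b)$ along $F$, and $\xi\alpha$ denotes its restriction to $W$. For $r=1$, $W$ is a blowup and $\xi$ is the pullback.
\item $(a,b)=(2,0)$, so that $W$ is a $\bP^1$-bundle over $F$. Put $W_1=F$ and $\xi\alpha=\pi^*\alpha\otimes\cO(-1)$.
\end{itemize}
In both cases $K(W)=\sod{\xi K(W_1),\iota K(F)}$ comes from the usual semiorthogonal decomposition of $\D(W)$.

For $\gamma\in H^{\mathrm{even}}(\fB)$ let $\gamma(\zeta)\in H_F[\zeta]$ be its restriction to $F$, where $\zeta$ gives the hyperplane class of $\bP(N_+)$. Each class on $W$ extends uniquely to $\fB$ with $\deg_\zeta<a$. In the first case each class on $W_1$ extends uniquely with $\deg_\zeta<b$.

Fix $\tau^*\in H^2(\fB;\bC)$ with $\tau^*(\zeta)=\tau_F^*+\zeta\log q$ and $\log q=\pi i(b-c/2)$. Choose integral nef classes $\omega_i$ on $\overline W$ with ample sum. We use the parameters
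\[
\tau=\tau^*+\textstyle\sum\omega_i\log Q_i+\sigma,\qquad\sigma\in H_W,
\]
and call $Q=\sigma=0$ the \emph{origin}. For $\log\kappa=\pm\pi i/2$ put
\begin{equation}\label{eq:init}
\varsigma(\kappa)=c\kappa+\tau^*_F-c_1(N_+\oplus N_-)\log\kappa+\pi i\,c_1(N_-)\in H_F.
\end{equation}

\begin{thm}[\cite{I2,IK,GYY}]\label{thm:formal}
There is an invertible formal change of variables $\tau\mapsto(\varsigma_{W_1},\varsigma_F)$, each component being $\sum\omega_i\log Q_i$ plus a power series in $Q$ and $\sigma$. There is also an isomorphism $\Psi=(\Psi_{W_1},\Psi_F)$ over $\bC[[z,Q,\sigma]]$, preserving pairings, from the quantum connection of $W$ to the sum of the pullbacks of those of $W_1$ and $F$. At the origin, omitting the logarithms and giving $z$ and $H^2$ degree one, the following hold modulo terms of higher degree:
\begin{enumerate}
\item $\varsigma_F=\varsigma(-i)$, and $\Psi_F(j_*\pi^*\delta)=C\delta$ for a constant $C\ne0$;
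\item if $b=0$, the same is true for $W_1$, with $\varsigma_{W_1}=\varsigma(i)$;
\item if $b>0$, then $\varsigma_{W_1}=\tau^*|_{W_1}$, and $\Psi_{W_1}(\gamma|_W)=\gamma|_{W_1}$ when $\deg_\zeta\gamma<a$.
\end{enumerate}
\end{thm}

This is \cite[Theorem 5.18]{I2} for blowups, the main theorem of \cite{IK} for bundles, and that of \cite{GYY} for flips. Their series are homogeneous, which allows us to give $q$ a numerical value. The leading terms are those of the Fourier transforms defining $\Psi$: the stationary phase term in (1) and (2), and the Kirwan map in (3). For blowups they are listed in \cite[\S2]{I3}.

\subsection{The decomposition converges}

Let $S_+$ be the sector $|\arg z|<3\pi/4$, and let $S_-=-S_+$. The next proof combines the Riemann--Hilbert gluing proposed in \cite{I4} with the Birkhoff reconstruction of \cite[\S5.8]{I2}.

\begin{prop}\label{prop:analytic}
If $W_1$ and $F$ are convergent, then so is $W$. Near the origin the change of variables converges, and $\Psi$ is the asymptotic expansion of a flat isomorphism $\Psi_+$ defined for $z\in S_+$.
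\end{prop}
\begin{proof}
As coordinates we use $Q$ and the displacement of $(\varsigma_{W_1},\varsigma_F)$, without its logarithms, from its value at the origin. The direct sum connection $\nabla^\oplus$ converges near the origin. Indeed, the Euler flow makes the components of higher degree, and the variable of the flipped curve in $W_1$, as small as we like.

At the origin each summand is regular singular in $z$ up to an exponential factor, and the two eigenvalues are distinct and imaginary. So the value of $\Psi$ there has unique flat lifts $\Psi^0_\pm$ on $S_\pm$. By uniqueness they intertwine the residues $\omega_i/z$. Hence on each component of $S_+\cap S_-$, the automorphism $R=\Psi^0_+(\Psi^0_-)^{-1}$ extends to a flat automorphism of $\nabla^\oplus$ which is holomorphic in the parameters. The difference $R-1$ is a single off-diagonal block. It satisfies an equation in $z$ whose leading eigenvalues are close to their value at the origin, so it decays exponentially as $z\to0$, uniformly in the parameters.

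By the Malgrange--Sibuya theorem with parameters \cite[\S II.6]{Sa}, we can write $R=G_+G_-^{-1}$, where the $G_\pm$ are invertible on $S_\pm$ and have a common asymptotic expansion $\widehat G$. We normalize them so that $G_\pm=\Psi^0_\pm$ at the origin. The connections $G_\pm^{-1}\nabla^\oplus G_\pm$ glue to a meromorphic connection $\nabla'$ near $z=0$. The series $g=\widehat G^{-1}\Psi$ is a formal isomorphism from the quantum connection of $W$ to $\nabla'$, and $g=1$ at the origin.

Write the fundamental solutions of these two connections in the parameter directions as $J\prod Q_i^{-\omega_i/z}$ and $J'\prod Q_i^{-\omega_i/z}$, with $J=J'=1$ at the origin. Then $J'=gJ$. The Taylor coefficients of $g$ involve only nonnegative powers of $z$, and those of $J-1$ only negative powers. On a small circle in $z$, the loop $J'$ is holomorphic in the parameters and close to $1$, so it has a Birkhoff factorization depending holomorphically on them. This factorization is unique order by order. Therefore $g$ and $J$ converge.

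The $z^{-1}$ coefficient of $J$ determines the quantum product of $W$, and $J1=1-\sigma/z+O(z^{-2})$ determines the change of variables. We put $\Psi_+=G_+g$. Finally, choose the $\omega_i$ to span the N\'eron-Severi space of $\overline W$. A curve class is determined by its degrees against the $\omega_i$ and $c_1(W)$, and the last degree is fixed by the insertions. So there is no cancellation in the Taylor coefficients, and $U_W\neq\emptyset$.
\end{proof}

\subsection{Compatibility with the Gamma class}

\begin{prop}\label{prop:gamma}
There are nonzero constants $C_1,C_2$ such that
\[
\Psi_+s_W(\xi\alpha)=(C_1s_{W_1}(\alpha),0),\qquad\Psi_+s_W(\iota\beta)=(0,C_2s_F(\beta)).
\]
\end{prop}
\begin{proof}
By flatness we may remove the factor $\prod Q_i^{-\omega_i/z}$ and work at the origin. Only curves in the fibers of $\pi$ contribute there. Let $\nu_l$ and $\nu'_k$ be the Chern roots of $N_+$ and $N_-$. For $\deg_\zeta\gamma<a$ we have
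\[
e^{-\tau^*/z}L_W^{-1}\gamma|_W=\gamma|_W+\sum_{d\ge1}q^dj_*\left[\gamma(\zeta+dz)\frac{\prod_k\prod_{m=1}^{d-1}(\nu'_k-\zeta-mz)}{\prod_l\prod_{m=1}^d(\nu_l+\zeta+mz)}\right].
\]
Indeed, the corrections are universal expressions in the Chern roots, given by Givental's equivariant mirror theorem for $\cO(-1)^{\oplus b}\to\bP^{a-1}$ \cite{Gi}. Applying $\gamma(zq\partial_q)$ to his series gives the displayed sum, and no further correction is needed because this sum is $O(z^{-1})$.

Now use \eqref{eq:homog}, the fact that $L_W^{-1}(-z)$ is adjoint to $L_W(z)$, and the functional equation of $\Gamma$. For a $K$-class $\alpha$ on $\fB$ we obtain
\begin{equation}\label{eq:mellin}
(2\pi)^{\dim W/2}(\gamma|_W,z^\mu s_W(\alpha))=\int_{W_1}\gamma\,e^{-\tau^*}z^{c_1}\hG_{W_1}\Ch(\alpha)+\sum_{d\ge0}\Res_{\zeta=-d}I(\zeta),
\end{equation}
where the first term is omitted if $b=0$, and
\[
I(\zeta)=\Big(\frac{q}{z^c}\Big)^{-\zeta}\int_F\gamma(\zeta)e^{-\tau^*_F}z^{c_1(F)+c_1(N_+\oplus N_-)}\hG_F\Ch(\alpha)(\zeta)\prod_l\Gamma(\nu_l+\zeta)\prod_k\Gamma(\nu'_k-\zeta).
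\]
The residue at $0$ is the difference between the classical integrals over $W$ and $W_1$, by the localization formula.

The class $\iota\beta$ extends to a class on $\fB$ which vanishes on the other quotient and has Chern character $\Ch(\beta)\prod_k(1-e^{-2\pi i(\nu'_k-\zeta)})$ along $F$. By the reflection formula, \eqref{eq:mellin} is then a combination of derivatives of a Meijer function $G^{a,0}_{b,a}$ of $(\kappa/z)^c$, with $\kappa=-i$. Barnes' expansion \cite[\S5.7]{Lu} reads
\[
\sum_{d\ge0}\Res_{\zeta=-d}\frac{\prod\Gamma(\nu_l+\zeta)}{\prod\Gamma(\zeta-\nu'_k)}\Big(\frac\kappa z\Big)^{-c\zeta}=\text{const}\cdot e^{-c\kappa/z}\Big(\frac\kappa z\Big)^{\frac{1-c}2+\sum\nu_l+\sum\nu'_k}(1+O(z)).
\]
It holds for $|\arg(\kappa/z)|<3\pi/2$, locally uniformly in the roots. So $e^{c\kappa/z}s_W(\iota\beta)$ has moderate growth on all of $S_+$, which forces $\Psi_+s_W(\iota\beta)=(0,s_F(\beta'))$ for some $\beta'$.

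To find $\beta'$, pair with $j_*\pi^*\delta$, for which $\gamma(\zeta)=\delta\prod(\nu'_k-\zeta)$. Apart from a nonzero constant, a power of $z$ and the exponential, the expansion gives
\[
\int_F\delta\,e^{-\varsigma(\kappa)_1}z^{c_1(F)}\hG_F\Ch(\beta)+O(z^{1/2}),
\]
with $\varsigma(\kappa)$ as in \eqref{eq:init}. Since $\Psi$ preserves pairings, Theorem \ref{thm:formal}(1) and \eqref{eq:homog} give the same expression with $\beta'$ in place of $\beta$. Hence $\beta'=C_2\beta$. If $b=0$, tensoring by $\cO(-1)$ replaces $\kappa$ by $e^{\pi i}\kappa$, which proves the claim for $\xi$ as well.

Suppose $b=r>0$ and $\alpha$ has weights in $[0,r)$. On the line $\re\zeta=\frac12$ the Gamma factors decay like $e^{-(2r+1)\pi|\zeta|/2}$, up to a power of $|\zeta|$. For $0\le k<r$ and $z\in S_+$ we have $|\arg(q/z)-2\pi k|<(2r+1)\pi/2$. So the sum of residues in \eqref{eq:mellin} is a convergent integral along this line, and is $O(z^{1/2})$. Thus $s_W(\xi\alpha)$ has moderate growth on $S_+$, and $\Psi_+s_W(\xi\alpha)=(s_{W_1}(\alpha'),0)$ for some $\alpha'$.

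If $\deg_\zeta\gamma<b$ and $\deg_\zeta\gamma'<a$, then $\int_W\gamma\gamma'=\int_{W_1}\gamma\gamma'$, because the difference is the total residue of a rational function of degree at most $-2$. Theorem \ref{thm:formal}(3) therefore gives
\[
(\gamma|_{W_1},z^\mu s_{W_1}(\alpha'))=(\gamma|_W,z^\mu s_W(\xi\alpha))+O(z^{1/2}).
\]
By \eqref{eq:homog} the left side agrees with its classical value up to $O(z^{1/2})$. Comparing with \eqref{eq:mellin} shows that $\alpha'=\alpha$.
\end{proof}

Both propositions persist under the real Euler flow and translation by $H^0$. Another branch of $\log q$ changes $\xi$ and $\iota$ by a line bundle.

\begin{rem}
Shen and Shoemaker \cite{ShS} determined the growth of these sections in the extremal theory, also using Meijer functions. That the grade restriction rule is the condition for a Mellin-Barnes integral to converge is an idea from \cite{HHP}.
\end{rem}

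We call the Stokes decomposition of $K(V)$ \emph{categorical} if its projectors are induced by those of a semiorthogonal decomposition of $\D(V)$. This property is invariant under mutation.

\begin{cor}\label{cor:surfaces}
If $\dim V\le2$, then $V$ is convergent and its Stokes decomposition is categorical.
\end{cor}
\begin{proof}
If $K_V$ is nef, the quantum product is classical and there is one eigenvalue. The case of $\bP^2$ is in \cite{GGI}. Every other $V$ is obtained from these by forming $\bP^1$-bundles and blowing up points on surfaces, so Propositions \ref{prop:analytic} and \ref{prop:gamma} apply.
\end{proof}

\section{Monodromy of the quantum connection and the master space}

We now fix $f:\D(Z)\to\D(X)$ of type (a), (b) or (c), and assume that $X$ and $Z$ are convergent.

\subsection{The master space and its eigenvalues}\label{sect:master}

A \emph{free crepant wall crossing} is given by a smooth projective variety $M$ with a $\bC^*$-action which is free away from three fixed components. Two of them are divisors $Y$ and $Y'$, the source and the sink. The third component $F$ has normal bundle $N\oplus N'$, with opposite weights $\pm1$ and equal ranks $r$. The varieties $Y$ and $Y'$ are the two GIT quotients of $M$, and $M$ is the master space of Thaddeus \cite{Th}. Simple wall crossings for reductive groups reduce to this situation; see \cite{GYY}. For $r\ge2$ the map $Y\dashrightarrow Y'$ is an ordinary flop, with exceptional locus $F\xleftarrow{\pi}E=\bP(N)\xrightarrow{j}Y$.

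Case (b) is the case $r\ge2$ with $(Y,F)=(X,Z)$. Any smooth divisor $F\subset Y$ gives an example with $r=1$ and $E=F$, namely the blowup of $Y\times\bP^1$ along $F\times\{\infty\}$. We use this with $(Y,F)=(X,Z)$ in case (a), and with $(Y,F)=(Z,X)$ in case (c).

Let $\ell_1$ and $\ell_2$ be the classes of the orbits joining $F$ to $Y'$ and to $Y$. Put $h_1=[Y']$ and $h_2=[Y]$, so that $h_i\cdot\ell_j=\delta_{ij}$. Then $c_1(M)=h_1+h_2+c_1(Y)$, where the last term occurs only in case (c). The variety $M$ maps to the quotient $\overline Y$ on the wall, which is $Y$ itself if $r=1$. The general fiber is a $\bP^1$ of class $\ell_1+\ell_2$, and a fiber over $F$ consists of two copies of $\bP^r$ meeting in a point. In particular $c_1(M)$ is relatively ample. Fix an integral ample class $\omega$ on $\overline Y$.

The $\bP^r$-bundle swept out by the curves $\ell_1$ can be flipped, or contracted if $r=1$. The result is a $\bP^1$-bundle $P\to Y$, with $E$ lying in one of its sections. This is a wall of type $(r+1,r)$ for the diagonal action on $M\times\bP^1$. On $P$ the class $h_2-h_1$ is pulled back from $Y$, and it has degree one on lines in the fibers of $E\to F$. The symmetric statements hold for $\ell_2$ and $Y'$.

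We study the family of parameters
\begin{equation}\label{eq:family}
\tau=\pi i\big(r-\tfrac12\big)(h_1+h_2)+(h_2-h_1)\log x+\omega\log t+\sigma,\qquad\eps=x^{-1/2}-x^{1/2}.
\end{equation}
The variables $q_i=e^{\tau_1\cdot\ell_i}$ at $\sigma=0$ satisfy $(-1)^rq_1=-i/x$ and $(-1)^rq_2=-ix$. Note that $\log x$ is a holomorphic function of $\eps$ on the strip $|\im\eps|<2$.

\begin{lem}\label{lem:base}
$M$ is convergent. Fix $\eps_0\gg0$. For $\eps$ near $\eps_0$ and small $t$ and $\sigma$, the quantum connection of $M$ is isomorphic on $S_+$ to the sum of those of $Y$, $Y$ and $F$, along a local isomorphism of parameter spaces. The last two summands correspond to isometric embeddings $\xi:K(Y)\to K(M)$ and $\iota:K(F)\to K(M)$ as in Proposition \ref{prop:gamma}, and
\begin{equation}\label{eq:gluing}
\chi(\xi\alpha,\iota\beta)=\chi(\alpha,j_*\pi^*\beta),\qquad\chi(\iota\beta,\xi\alpha)=0.
\end{equation}
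\end{lem}
\begin{proof}
Convergence follows by applying Proposition \ref{prop:analytic} to $P$ and then to $M$. After the Euler flow for time $\log x$, the logarithmic part of \eqref{eq:family} is
\[
(2h_2+c_1(Y)+m\omega)\log x+\omega\log(tx^{-m}).
\]
For $m\gg0$ this has the form required in Section \ref{sect:walls} for $W=M$ and $W_1=P$. Now flow back. Modulo $H^0$, the parameter of $P$ is given by \eqref{eq:family} up to an error which is small when first $x$, and then $t$ and $\sigma$, are small. Since $h_2-h_1+m\omega$ is ample on $Y$, Section \ref{sect:walls} applies again with $W=P$. We compose the two decompositions.

Suppose a class in the window $[0,r)$ restricts to $\alpha_P$ on $P$, and has weight zero part $\alpha_0$ along $F$. The line bundles $\cO(-k)$ with $0<k<r$ are acyclic on both $\bP^r$ and $\bP^{r-1}$. So its pairing with $\iota\beta$ is $\chi(\alpha_0,\beta)$, and $\alpha_0=\pi_*(\alpha_P|_E)$. Taking $\alpha_P$ to be the pullback of $\alpha$ and using duality for $\pi$, we obtain \eqref{eq:gluing} up to a sign and a line bundle on $E$. That line bundle is a product of line bundles from $F$ and $Y$. We absorb the sign and these line bundles into $\iota$ and $\xi$, translating the parameters of $F$ and $Y$ by $2\pi i$ times integral classes.
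\end{proof}

\begin{lem}\label{lem:spectrum}
At $\sigma=0$ and in the limit $t\to0$, the eigenvalues of $M$ along \eqref{eq:family} are
\[
2i,\qquad-2i,\qquad-i(2+\eps^2).
\]
At $\eps_0$ they belong to the three summands of Lemma \ref{lem:base}, in this order.
\end{lem}
\begin{proof}
In the limit only fibers of $M\to\overline Y$ contribute, so the characteristic polynomial is a homogeneous polynomial in $w,q_1,q_2$. Each summand of Lemma \ref{lem:base} then has a single eigenvalue, so there are at most three. Let $\ell$ be the class of a general fiber. A dimension count gives $c_1\star\ell=2[\mathrm{pt}]$ and $c_1\star[\mathrm{pt}]=2q_1q_2\ell$. Hence $\pm2\sqrt{q_1q_2}$ are eigenvalues. They are conjugate, so they have equal multiplicity, and taking the trace shows that the third eigenvalue is linear in $q_1,q_2$. By Theorem \ref{thm:formal} it is $(-1)^rq_1$ when $q_2=0$. By symmetry it is $(-1)^r(q_1+q_2)=-i(x+x^{-1})$.
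\end{proof}

\subsection{Monodromies are twists}

Let $\Delta$ be the closed rectangle $|\re\eps|\le\eps_0+1$, $|\im\eps|\le1$. Since $c_1(M)$ is relatively ample, the Euler flow carries \eqref{eq:family} into the large volume region once $t$ is small. So for small $t>0$, \eqref{eq:family} defines a map $\cU\to U_M$, where $\cU$ is the product of a convex neighborhood of $\Delta$ and a small ball of values of $\sigma$. In particular the collision at $\eps=0$ takes place inside $U_M$.

Let $\cU_0$ be a small ball around $(\eps_0,0)$. We identify $\Delta$ with $\Delta\times\{\sigma\}$ for a general small $\sigma$, and move $\eps_0$ slightly so that the base point $b_0=(\eps_0,\sigma)\in\cU_0$ is general.

\begin{thm}\label{thm:main}
For sufficiently small $t$, the quantum connection of $X$ has a continuation to $\cU$. Let $p_1,\dots,p_k$ be its poles on $\Delta$, and let $\gamma_1,\dots,\gamma_k$ be a distinguished system of clockwise loops around them, based at $b_0$, whose product is the boundary loop. Then there is a decomposition
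\[
K(Z)=\sod{B_1,\dots,B_k}
\]
such that the monodromy along $\gamma_j$ is $T_{B_j}$. It is obtained from the Stokes decomposition by mutating and then grouping consecutive summands, where groups may be empty. The poles with nontrivial monodromy tend to $x=1$ as $t\to0$.
\end{thm}

We allow apparent poles in this list, so we may assume $k\ge1$.

\begin{proof}
\emph{Step 1: a local system on the plane of eigenvalues.}
By Lemma \ref{lem:spectrum}, the eigenvalues near $2i$ stay in the upper half plane throughout $\cU$, and all others stay in the lower half plane. By Lemma \ref{lem:stokes}, the lower ones define a constant subspace $\cK\subset K(M)$. Lemma \ref{lem:base} identifies $\cK$ with $K(X)\oplus K(Z)$. Define
\[
\rho:\cK\to\Lambda=K(X)\oplus K(X),\qquad\rho(\alpha)=(\alpha,\alpha),\quad\rho(\beta)=(f\beta,0),
\]
for $\alpha\in K(X)$ and $\beta\in K(Z)$. Then $\rho$ satisfies \eqref{eq:sym}. On $K(X)$ this is Serre duality, on $K(Z)$ it is \eqref{eq:sym} for $f$, and on mixed terms it is \eqref{eq:gluing}.

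Let $\Sigma\subset\cU\times\bC_w$ be the hypersurface of lower eigenvalues. It is finite over $\cU$. At a general point of $\cU$ each of these eigenvalues has a summand $A\subset\cK$, and hence an operator $T_A$ on $\Lambda$. By Lemmas \ref{lem:stokes} and \ref{lem:twist}, the tuple of operators changes by Hurwitz moves along a path. The summands depend only on the point of $\cU$, so the tuple is fixed by the braid monodromy of $\Sigma$. These are exactly the Zariski--van Kampen relations. We obtain a local system $\bV$ on $(\cU\times\bC)\setminus\Sigma$ with fiber $\Lambda$ at $w=+\infty$. Its clockwise monodromy around an eigenvalue, reached along the horizontal ray from $+\infty$, is $T_A$.

At $b_0$ the summand $K(X)$ has a single eigenvalue, and its operator is
\[
T_{K(X)}(u_1,u_2)=(-u_2,-u_1).
\]
The other summands form the Stokes decomposition $\sod{A_1,\dots,A_m}$ of $K(Z)$. Their operators are $(u_1,u_2)\mapsto(T_{A_i}u_1,u_2)$. So the monodromy of $\bV$ permutes the two factors of $\Lambda$, and only one sheet of $\Sigma$ exchanges them. Meridians of an irreducible component are conjugate. This sheet is therefore a component by itself, and is the graph of a holomorphic function $\lambda$ on $\cU$.

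\smallskip
\emph{Step 2: the continuation.}
Let $\bF$ be the field of meromorphic functions on $\cU$. Let $\Sol$ be the $\bF$-space of formal solutions of $\nabla_{z\partial_z}y=0$ of the form
\[
y=e^{-\lambda/z}z^{-n/2}\hat y,\qquad\hat y\in H_M\otimes\bF((z)).
\]
The operators $\nabla_\phi$ make $\Sol$ a meromorphic flat bundle on $\cU$. Each $\phi\in H_M\otimes\bF[[z]]$ gives a map $y\mapsto(\phi,\hat y)$ from $\Sol$ to $\bF((z))$. Let $G^k\subset\Sol^*$ consist of the $z^k$ coefficients of those maps which take values in $z^k\bF[[z]]$.

The formation of $\Sol$ and $G^\bullet$ commutes with extension of $\bF$, as one sees by applying $\bF$-linear functionals to the coefficients of a solution. So we may compute them over $\cU_0$. There Lemma \ref{lem:base} identifies $\Sol$ with the span of the sections $s_X(\alpha)(\varsigma,z)$, where $\varsigma:\cU_0\to U_X$ is a submersion. For $\phi\in H^{2k}(X)$, equation \eqref{eq:homog} gives
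\[
e^{\lambda/z}z^{n/2}\big(\phi,s_X(\alpha)(\varsigma,z)\big)=z^k\big(\phi,s_X(\alpha)(\varsigma_1,1)\big)+O(z^{k+1}).
\]
So $G^\bullet$ is the pullback of the Hodge filtration along $\varsigma_1$. Thus $(\Sol,G^\bullet)$ is a continuation in the sense of Definition \ref{def:cont}.

Truncating a basis of $\Sol$ at high order gives a gauge transformation which removes the pole at $z=0$ from the $\lambda$-summand of the equation in $z$. It is defined and invertible outside a hypersurface in $\cU$. The sectorial lift of this summand has the same expansion, so its pole is removed as well. Hence, outside a hypersurface, $s_M(\alpha)$ has a locally uniform asymptotic expansion in $\Sol$ for every $\alpha$ in the summand $A_\lambda$ belonging to $\lambda$. By Lemma \ref{lem:stokes}(2), mutation does not change this expansion. The local system of flat sections of $\Sol$ therefore consists of the spaces $A_\lambda$, glued by mutations.

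\smallskip
\emph{Step 3: the double cover.}
Pull $\bV$ back along $w=\lambda-iv^2$ in cases (a) and (b), and along $w=\lambda+iv^2$ in case (c). The pullback splits into two summands. It extends across $v=0$ because $T_{K(X)}^2=1$. Let $\cL$ be the summand which is the first factor of $\Lambda$ at the preimage of $+\infty$ with $\re v>0$. It is a local system on the complement of $\widetilde\Sigma$, the preimage of the remaining components of $\Sigma$.

For $\alpha\in A_\lambda$, transport $\rho(\alpha)$ from $+\infty$ towards $\lambda$ along the horizontal ray. By the last formula of Lemma \ref{lem:twist}, the result does not jump when another eigenvalue crosses the ray. This identifies the flat sections of $\Sol$ with the $(-1)$-eigenspace of the local monodromy of $\bV$ at $\lambda$. That monodromy exchanges the two summands, so the eigenspace projects isomorphically onto each of them. We conclude that the flat sections of $\Sol$ form the local system $\cL|_{v=0}$, compatibly with the identifications with $K(X)$ at $b_0$.

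\smallskip
\emph{Step 4: turning the disc.}
Restrict everything to $\Delta$, and fix a small $\eta>0$. For small $t$ and $\sigma$, Lemma \ref{lem:spectrum} gives $|v^2-\eps^2|<\eta^2$ on $\widetilde\Sigma$. Over the connected set $|\eps|>\eta$, the curve $\widetilde\Sigma$ thus consists of two disjoint parts, near $v=\eps$ and near $v=-\eps$.

Over $\eps_0$, the monodromies of $\cL$ around the points near $\eps_0$ are $T_{A_1},\dots,T_{A_m}$. Those around the points near $-\eps_0$ are trivial, because there $\cL$ is the second factor of $\Lambda$. Let $C$ be the union of the irreducible components of $\widetilde\Sigma$ around which $\cL$ has nontrivial monodromy. Then $\cL$ extends to the complement of $C$, and $C$ avoids the part near $v=-\eps$. Hence
\begin{equation}\label{eq:tube}
C\subset\{|v-\eps|<3\eta\}\quad\text{over all of }\Delta.
\end{equation}
In particular $C$ meets $v=0$ only where $|\eps|<3\eta$.

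Put $y=v-\eps$ and consider the discs
\[
D_{e,s}=\{\eps=e-sy,\ |y|\le\tfrac12\},
\]
with $(e,s)$ in a small connected complex neighborhood of $[0,\eps_0]\times[0,1]$. By \eqref{eq:tube} their boundaries avoid $C$, so they all have the same intersection number with $C$. The disc $D_{\eps_0,0}$ lies in the fiber over $\eps_0$ and is transverse to $C$. The disc $D_{0,1}$ lies in $v=0$ and contains every point where $C$ meets $v=0$.

Transversality fails only on a proper analytic subset of the parameters $(e,s)$. We can therefore move $D_{\eps_0,0}$ through transverse discs to a disc arbitrarily close to $D_{0,1}$. On that disc, some distinguished system of loops has as its monodromies the nontrivial $T_{A_i}$. Another distinguished system refines $\gamma_1,\dots,\gamma_k$, and the two differ by Hurwitz moves. Base points are identified along paths outside the tube \eqref{eq:tube}. Changing such a path conjugates by a power of the total monodromy, which is again a Hurwitz move.

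By Lemma \ref{lem:twist}, applied now to $f$, these Hurwitz moves are realized by mutations of $\sod{A_1,\dots,A_m}$. Summands with trivial twist can first be moved to the end without changing the other twists, and then added to the last group. Summing the summands which belong to $p_j$ gives $B_j$, and the product of their twists is $T_{B_j}$.
\end{proof}

\begin{rem}
In case (b), the K\"ahler parameter of $X$ on $\cU_0$ is $\omega\log t+(h_2-h_1)\log x$ plus a bounded term. So $t$ and $x$ play the roles of the coordinates $q_0$ and $q'$ near the partial large volume limit of \cite[\S4]{HS}. The space $\cK$ plays the role of their category $\mathcal C_w$. A loop in $\eps$ winds the eigenvalues of $Z$ twice around $\lambda$, which is the braid of four mutations fixing their semiorthogonal decomposition. The double cover in Step 3 is modeled on the description of that decomposition by a disc with two cuts in \cite{KaS}.
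\end{rem}

\subsection{Counting the points of the discriminant}

Theorem \ref{thm:main} allows several Stokes summands to share a puncture. We now give a criterion, involving only $Z$ and $\omega|_Z$, which prevents this. Let $N_Z=\dim K(Z)$ and $\nu=N_Z(N_Z-1)$. Put $\fD_Z(\tau)=\prod_{i\ne j}(w_i-w_j)$, where the $w_i$ are the eigenvalues of $Z$ listed with multiplicity.

\begin{defn}
The class $\omega$ \emph{separates the eigenvalues} of $Z$ if there are a constant $C\ne0$ and a curve class $d$ such that, for every $\tau\in H_Z$,
\[
\fD_Z(\tau+\omega\log t)=Ce^{\tau_1\cdot d}\,t^{\omega\cdot d}(1+O(t)).
\]
By homogeneity, $c_1(Z)\cdot d=\nu$.
\end{defn}

\begin{ex}\label{ex:rankone}
Let $Z$ be Fano of Picard rank one, with simple eigenvalues at $\tau=0$. Projective spaces are examples. A monomial of $\fD_Z$ involving some $\tau_k$ with $k\ge2$ has $c_1\cdot d>\nu$. So every ample class separates the eigenvalues.
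\end{ex}

\begin{thm}\label{thm:count}
Suppose that $\omega$ separates the eigenvalues of $Z$, and that $f$ kills none of the $N_Z$ lines in the Stokes decomposition. Then for small $t$, exactly $N_Z$ of the points $p_j$ have nontrivial monodromy. The corresponding $B_j$ are lines, and they form a mutation of the Stokes decomposition.
\end{thm}
\begin{proof}
At $\sigma=0$ let $\fD(x,t)=\prod_{i\ne j}(w_i-w_j)$, taken over the eigenvalues of $M$ in the group belonging to $Z$. Let $\fD_0(x)$ be its leading coefficient in $t$. The characteristic polynomial of $M$ has coefficients in $\bC[x^{\pm1}][[t]]$. By Hensel's lemma and Lemma \ref{lem:spectrum}, $\fD_0$ is rational. Its poles lie in $\{0,\infty,1,-1\}$ in cases (a) and (b), and in $\{0,\infty,1\}$ in case (c). We claim that its order $m$ at $x=1$ is at most $\nu$.

Apply Theorem \ref{thm:formal} to the flip of $\ell_1$ near $x=0$, and to the flip of $\ell_2$ near $x=\infty$. In cases (a) and (b) we have $c_1(N\oplus N')=-c_1(Z)$. By \eqref{eq:init} and the Euler flow, the $H^2$ parameter of $Z$ at the two ends is $\omega\log t-c_1(Z)\log x$ and $\omega\log t+c_1(Z)\log x$, up to bounded terms. Since $\omega$ separates the eigenvalues, $\fD_0$ has a pole of order exactly $\nu$ at each end. The Euler flow for time $\pi i$ shows that $\fD_0(-x)=\fD_0(x)$. Counting zeros and poles gives $2m\le2\nu$.

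In case (c), the class $h_2-h_1$ is zero on $P$, and it is the pullback of $c_1(Z)$ on the $\bP^1$-bundle over $Y'$. The parameters at the two ends are $\omega\log t$ and $\omega\log t+c_1(Z)\log x$, up to bounded terms. So $\fD_0$ is regular at $0$ and has a pole of order $\nu$ at $\infty$. Again $m\le\nu$.

Choose a small closed disc around $\eps=0$ containing no other zero or pole of $\fD_0$, and take $\eta$ much smaller than its radius. For small $t$, and then small $\sigma$, the product $\prod_{i\ne j}(w_i-w_j)$ winds $m$ times along the boundary. By hypothesis every $T_{A_i}$ is nontrivial, so $C$ has $N_Z$ branches $v_i(\eps)$, and
\[
\prod_{i\ne j}(w_i-w_j)=\text{const}\cdot\prod_{i\ne j}(v_i+v_j)\prod_{i\ne j}(v_i-v_j).
\]
By \eqref{eq:tube} the first product on the right winds $\nu$ times. The second is holomorphic on the disc and winds $m-\nu\le0$ times, so it has no zeros. Over this disc $C$ is therefore a union of $N_Z$ disjoint graphs. By \eqref{eq:tube} and Rouch\'e's theorem, each of them meets $v=0$ once and transversally. Hence no grouping occurs in Step 4.
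\end{proof}

\subsection{Lifting the monodromy to autoequivalences}

\begin{cor}\label{cor:lift}
Suppose that the Stokes decomposition of $K(Z)$ is categorical, for instance that $\dim Z\le2$. Then there is a semiorthogonal decomposition $\D(Z)=\sod{\cB_1,\dots,\cB_k}$ such that
\[
\pi_1(\Delta\setminus\{p_1,\dots,p_k\})\to\Aut\D(X),\qquad\gamma_j\mapsto T_{f|_{\cB_j}},
\]
induces the monodromy of the quantum connection on $K(X)$. The boundary loop maps to $T_f$.
\end{cor}
\begin{proof}
Mutation and grouping can be carried out in $\D(Z)$, so the $B_j$ come from subcategories $\cB_j$. In all three cases the cotwist of $f$ is a shift of the Serre functor of $Z$. By the factorization theorem of \cite[\S4.3]{HS}, each $f|_{\cB_j}$ is spherical and the twists compose to $T_f$. The twist of $f|_{\cB_j}$ acts on $K(X)$ by $T_{B_j}$, and the fundamental group is free on the $\gamma_j$. For $\dim Z\le2$ use Corollary \ref{cor:surfaces}.
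\end{proof}

In case (b) we have $n=\dim Z+2r-1$, so $\dim Z\le2$ whenever $n\le5$. Combining Corollary \ref{cor:lift} with Theorem \ref{thm:count} gives the statement proposed in \cite[\S4.2]{HS}.

\begin{cor}\label{cor:FEC}
Suppose that $\omega$ separates the eigenvalues of $Z$, and that the Stokes decomposition is given, up to mutation, by a full exceptional collection of sheaves. This holds for projective spaces by Example \ref{ex:rankone} and \cite{GGI}. Then exactly $N_Z$ punctures have nontrivial monodromy. Their monodromies are induced by the spherical twists $T_{f(E_1)},\dots,T_{f(E_{N_Z})}$, for a full exceptional collection $E_1,\dots,E_{N_Z}$ obtained from the given one by mutation.
\end{cor}
\begin{proof}
It remains to check that $f$ does not kill the class of an exceptional sheaf $\mathcal E$. In cases (a) and (b), $f(\mathcal E)$ is a nonzero sheaf on a projective variety, so its class is nonzero. In case (c), Serre duality gives $\operatorname{Hom}(\mathcal E\otimes K_Z^{-1},\mathcal E)=0$, and $f(\mathcal E)$ is spherical, hence nonzero. If $n$ is even its class is nonzero by \eqref{eq:sym}. For any $n$, the vanishing of its class would give $[\mathcal E]=[\mathcal E\otimes K_Z]$. This class would then be orthogonal on both sides to the other members of the collection, so its line would be a Stokes summand for every choice of paths. By Lemma \ref{lem:stokes}, tensoring by a line bundle permutes the finitely many Stokes lines with this property. It acts unipotently, so it would fix $[\mathcal E]$. For an ample line bundle this forces $\mathcal E$ to have finite support, which contradicts $\chi(\mathcal E,\mathcal E)=1$.
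\end{proof}

\begin{rem}
Some hypothesis on the Stokes decomposition is necessary. If $f$ is injective on $K(Z)$, the image of $T_{B_j}-1$ is $f(B_j)$. So if the monodromy is induced by autoequivalences, the $B_j$ are defined over $\mathbb Q$. In the situation of Theorem \ref{thm:count} the Stokes lines are then rational, which is part of Gamma conjecture II for $Z$.
\end{rem}

\begin{ex}
Let $X$ be a convergent Calabi-Yau threefold containing a plane. There are three punctures with nontrivial monodromy. For suitable loops the monodromies are the twists by $\cO_{\bP^2},\cO_{\bP^2}(1),\cO_{\bP^2}(2)$. Thus the familiar monodromy of local $\bP^2$ holds on all of $K(X)$, whatever other curves $X$ contains.
\end{ex}

\begin{ex}
Let $Z$ be a Hirzebruch surface in a convergent Calabi-Yau threefold, whose ruling is contracted at a wall of the K\"ahler cone. Take $\omega$ close to that wall. A monomial $e^{\tau_1\cdot d}\tau_2^k$ of $\fD_Z$ has $c_1\cdot d=12+k$. Its degree over the base is at least two, because the fibers alone give two double eigenvalues. The monomial with base degree two and $k=0$ occurs, by Theorem \ref{thm:formal}, and it has the least $\omega$-degree. So $\omega$ separates the eigenvalues. There are four punctures with nontrivial monodromy, and for suitable loops the monodromies are the twists by four line bundles on $Z$.
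\end{ex}

\begin{ex}
Consider a flop of type (b) of a convergent Calabi-Yau fourfold, so that $Z$ is a curve. If $Z$ is rational, the window shift splits into two monodromies, the twists by $f(\cO)$ and $f(\cO(1))$. If $Z$ has positive genus, there is a single puncture with nontrivial monodromy, and that monodromy is the window shift.
\end{ex}

\end{document}
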